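# Approximating submodular functions everywhere: tight bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how well a submodular function on $n$ elements can be approximated on all sets using polynomially many value queries. For monotone functions the answer is $\Theta(\sqrt{n/\log n})$; the previous upper bound was $O(\sqrt n\log n)$. For arbitrary nonnegative functions it is $\Theta(n)$; the previous bounds were $\Omega(\sqrt{n/\log n})$ and $O(n^2)$. Both upper bounds are attained in polynomial time. We deduce tight bounds for three optimization problems of Svitkina and Fleischer.

## 1. Introduction

Let $V=[n]$, and let $f:2^V\to\mathbb R_{\ge0}$ be submodular and given by a value oracle. An **$\alpha$-sketch** of $f$ is a function $U$, evaluable without the oracle, such that
$$f(S)\le U(S)\le\alpha f(S)\qquad\text{for all }S\subseteq V.$$
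Finding one is the problem of *approximating $f$ everywhere* [1, 2]. Running times count oracle calls, arithmetic operations and biased coin flips. Our lower bounds apply to adaptive randomized algorithms with unlimited computation and success probability at least $2/3$.

### Previous results

Svitkina and Fleischer [1] proved lower bounds of $\Omega(\sqrt{n/\log n})$ for several problems. They matched these for sparsest cut and uniform load balancing. They left gaps for approximation everywhere and non-uniform load balancing, and their algorithms for balanced cut and cardinality-constrained minimization violate the constraint.

For monotone functions, Goemans, Harvey, Iwata and Mirrokni [2] compute an $O(\sqrt n\log n)$-sketch, and a $\sqrt{n+1}$-sketch for matroid rank functions. Cohavi and Dobzinski [4] obtain factor $\widetilde O(\sqrt n)$ with fewer queries. For nonnegative functions with $f(\emptyset)=f(V)=0$, Devanur, Dughmi, Schwartz, Sharma and Singh [3] compute an $n^2/4$-sketch.

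The table compares our results with the best earlier bounds known to us, for polynomially many queries. In every row the earlier lower bound is $\Omega(\sqrt{n/\log n})$ [1, 2].

| Problem | Earlier upper bound | This paper |
|---|---|---|
| Approximation everywhere, monotone | $O(\sqrt n\log n)$ [2] | $\Theta(\sqrt{n/\log n})$ |
| Approximation everywhere, nonnegative | $O(n^2)$ [3] | $\Theta(n)$ |
| Non-uniform load balancing | $O(\sqrt{n\log n})$ [1] | $\Theta(\sqrt{n/\log n})$ |
| Minimization with a cardinality lower bound | $O(\sqrt{n/\log n})$, reaching half the required cardinality [1] | $\Theta(\sqrt{n/\log n})$, without violation |
| Weighted $\frac12$-balanced cut | bicriteria [1] | $\Theta(n)$, with unlimited computation |

### New results

**Theorem 1 (monotone functions).** Let $f$ be monotone.

(a) For any $1\le k\le n$, a randomized algorithm running in time $O(e^kn^3\log n)$ outputs a list of affine functions $\ell(S)=a_0+\sum_{i\in S}a_i$ with nonnegative coefficients. Each satisfies $\ell\ge f$. With probability at least $1-e^{-n}$, their minimum is a $6\sqrt{n/k}$-sketch. In particular, a $6\sqrt{n/\ln n}$-sketch can be found in polynomial time.

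(b) For $n^4\le q\le2^n$, the best factor attainable with $q$ queries is $\Theta(\sqrt{n/\log q})$.

(c) A $\sqrt n$-sketch can be found deterministically in polynomial time.

**Theorem 2 (general upper bound).** A deterministic polynomial-time algorithm finds a $2n$-sketch of any nonnegative submodular function. The sketch stores $O(n^2)$ numbers and is evaluated in time $O(n^2)$.

**Theorem 3 (general lower bound).** Fix an integer $d\ge1$ and let $n$ be sufficiently large. On nonnegative submodular functions, no algorithm making at most $n^d$ queries achieves factor $n/(300d)$ for either of these problems:

(a) approximation everywhere;

(b) weighted $\frac12$-balanced cut: given weights $\omega\ge0$, minimize $f(S)$ subject to $\omega(S)=\omega(V)/2$.

**Theorem 4 (optimization).** The following problems have randomized polynomial-time $O(\sqrt{n/\log n})$-approximations:

(a) minimizing a monotone $f$ over any set family on which nonnegative linear costs can be minimized within a constant factor in polynomial time;

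(b) minimizing any nonnegative submodular $f$ subject to $\omega(S)\ge W$, for arbitrary weights $\omega\ge0$;

(c) non-uniform load balancing: given nonnegative monotone submodular $f_1,\dots,f_m$, partition $V$ into $V_1,\dots,V_m$ to minimize $\max_h f_h(V_h)$.

### Preliminaries

Write $f(i\mid R)=f(R\cup\{i\})-f(R)$ and $f(i)=f(\{i\})$. Submodularity and nonnegativity give
$$f(X\cup Y)\le f(X)+f(Y),\qquad f(X\cap Y)\le f(X)+f(Y).\tag{1}$$
Submodular functions can be minimized in strongly polynomial time [9]. Their minimizers are closed under intersection, and the smallest one can be found with $O(n)$ minimizations.

## 2. Upper bounds for monotone functions

Assume $f(\emptyset)=0$. In general we sketch $f-f(\emptyset)$ and add the constant back, which does not increase the factor.

Our affine upper bounds are of the type introduced by Nemhauser, Wolsey and Fisher [10]. As in [1], we use a sample that is unusually informative about a given set with inverse-polynomial probability. The new ingredient is an adaptive sampling rule, analyzed by a change of measure.

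### The random scan

Put $\varepsilon=\sqrt{k/n}$. A **scan at scale $\beta>0$** starts with $R_0=\emptyset$. For $i=1,\dots,n$, it computes $m_i=f(i\mid R_{i-1})$ and accepts $i$ with probability
$$p_i=\frac{\varepsilon}{1+km_i/\beta}.$$
Here $R_i$ is the set of elements accepted in the first $i$ steps. With $R=R_n$, the output is
$$\ell(T)=\sum_{i\in T\cup R}m_i .$$

This function is affine in $T$ with nonnegative coefficients. Since $R_{i-1}\subseteq(T\cup R)\cap[i-1]$, we always have
$$f(T)\le f(T\cup R)=\sum_{i\in T\cup R}f\bigl(i\mid(T\cup R)\cap[i-1]\bigr)\le\ell(T).\tag{2}$$

**Lemma 5.** If $f(S)\le\beta$, then $\ell(S)\le3\beta\sqrt{n/k}$ with probability at least $e^{-k}/3$.

*Proof.* Every run satisfies
$$\sum_{i\in S\cap R}m_i\le\sum_{i\in S\cap R}f(i\mid S\cap R_{i-1})=f(S\cap R)\le\beta.\tag{3}$$

Let $\mathbb P$ be the law of the scan. For the analysis only, let $\widetilde{\mathbb P}$ be the law of a modified scan that accepts each $i\in S$ with probability $\varepsilon$ and each $i\notin S$ with probability $p_i$.

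The set $R$ determines the whole run. Steps with $i\notin S$ have the same conditional probabilities under both laws. Rejecting $i\in S$ is at least as likely under $\mathbb P$, since $p_i\le\varepsilon$. Hence (3) and $1+x\le e^x$ give
$$\mathbb P(R)\ge\widetilde{\mathbb P}(R)\prod_{i\in S\cap R}\frac1{1+km_i/\beta}\ge e^{-k}\,\widetilde{\mathbb P}(R).\tag{4}$$

The value $m_i$ is determined before the decision on $i$. Using (3) and $p_im_i\le\varepsilon\beta/k$, we get
$$\widetilde{\mathbb E}\sum_{i\in S}m_i=\frac1\varepsilon\,\widetilde{\mathbb E}\sum_{i\in S\cap R}m_i\le\frac\beta\varepsilon,
\qquad
\widetilde{\mathbb E}\sum_{i\in R\setminus S}m_i=\widetilde{\mathbb E}\sum_{i\notin S}p_im_i\le\frac{n\varepsilon\beta}{k}.$$
Thus $\widetilde{\mathbb E}\,\ell(S)\le2\beta\sqrt{n/k}$. By Markov's inequality, the desired event has $\widetilde{\mathbb P}$-probability at least $1/3$. Now apply (4). ∎

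**Proof of Theorem 1(a).** Run $\lceil6ne^k\rceil$ independent scans at each scale
$$\beta=2^rf(i),\qquad f(i)>0,\quad 0\le r\le\lceil\log_2n\rceil.$$
List their outputs together with $\ell_0(T)=\sum_{i\in T}f(i)$. This takes time $O(e^kn^3\log n)$. Every listed function dominates $f$, by (1) and (2).

If $f(S)=0$, then $\ell_0(S)=0$. Otherwise,
$$\max_{i\in S}f(i)\le f(S)\le n\max_{i\in S}f(i),$$
so some scale satisfies $f(S)\le\beta\le2f(S)$. By Lemma 5, the probability that no scan at this scale has $\ell(S)\le6\sqrt{n/k}\,f(S)$ is at most $e^{-2n}$. A union bound over all $S$ gives failure probability at most $2^ne^{-2n}\le e^{-n}$. ∎

### A deterministic sketch

**Proof of Theorem 1(c).** Discard the elements with $f(i)=0$, which do not affect $f$. We use Fujishige's lexicographically optimal base [7]. This is a vector $w\ge0$ satisfying $w(T)\le f(T)$ for every $T$, with equality on every sublevel set $\{i:w_i\le\theta\}$. It is computable with polynomially many submodular minimizations. Equality at $\theta=0$ shows that every $w_i$ is positive.

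Fix $S$. Put $x_i=f(i\mid S\cap[i-1])$ for $i\in S$, and $x_i=0$ otherwise. Then $x(S)=f(S)$, $0\le x_i\le f(i)$, and $x(T)\le f(T)$ for every $T$. Therefore
$$\sum_i\frac{x_i}{w_i}=\int_0^\infty x(\{i:w_i\le1/\tau\})\,d\tau\le\int_0^\infty w(\{i:w_i\le1/\tau\})\,d\tau\le n.$$
By Cauchy–Schwarz,
$$f(S)^2\le n\sum_{i\in S}x_iw_i\le n\sum_{i\in S}f(i)w_i\le nf(S)\,w(S)\le nf(S)^2.$$
Hence $U(S)=\bigl(n\sum_{i\in S}f(i)w_i\bigr)^{1/2}$ is a $\sqrt n$-sketch. ∎

## 3. A $2n$-sketch for nonnegative functions

We now prove Theorem 2. The function $f$ need not be monotone or vanish on $\emptyset$.

### Parametric minimizers

For nonempty $S$ and $\theta\ge0$, define
$$\psi_S(\theta)=\min_{T\supseteq S}\bigl(f(T)+\theta|T\setminus S|\bigr),\qquad \mu_S=\psi_S(0).$$
Let $T_S(\theta)$ be the smallest minimizer. The next lemma collects standard facts about parametric minimization [7, 8].

**Lemma 6.** There are numbers $w_S(b)\ge0$, for $b\notin S$, such that:

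1. $b\in T_S(\theta)$ if and only if $\theta<w_S(b)$.
2. $\sum_{b\notin S}w_S(b)=f(S)-\mu_S$.
3. If $S\subseteq S'$, then $\mu_S\le\mu_{S'}$, and $w_S(b)\le w_{S'}(b)$ for all $b\notin S'$.
4. $f(T_S(\theta))\le\mu_S+n\theta$.

*Proof.* Let $S\subseteq S'$ and $\theta\ge\theta'$. Write $T=T_S(\theta)$ and $T'=T_{S'}(\theta')$. Submodularity and the optimality of $T'$ give
$$f(T\cap T')-f(T)\le f(T')-f(T\cup T')\le\theta'|T\setminus T'|\le\theta|T\setminus T'|.$$
So $T\cap T'$ also attains $\psi_S(\theta)$, and minimality implies
$$T_S(\theta)\subseteq T_{S'}(\theta').\tag{5}$$

The function $\psi_S$ is a minimum of finitely many affine functions. Its right derivative is the smallest slope attaining the minimum, namely $|T_S(\theta)\setminus S|$. This is a right-continuous step function that vanishes for large $\theta$. Together with the nesting (5), this proves item 1.

For large $\theta$ we have $\psi_S(\theta)=f(S)$, so integrating the derivative proves item 2. Item 3 follows from the definition of $\mu_S$ and from (5) with $\theta=\theta'$. Finally, $f(T_S(\theta))\le\psi_S(\theta)\le\mu_S+n\theta$. ∎

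### The sketch

Write $a$ for $\{a\}$ in subscripts. Let $\bar\mu,\bar w,\bar T$ denote the corresponding objects for the submodular function $\bar f(T)=f(V\setminus T)$. Store $f(\emptyset)$, $f(V)$, and
$$\mu_a,\quad\bar\mu_a,\quad w_a(b),\quad\bar w_a(b)\qquad(a\ne b).$$

Set $U=f$ on $\emptyset$ and $V$. For any other $S$, put
$$\rho_b=\max_{a\in S}w_a(b)\quad(b\notin S),\qquad
\rho_a=\max_{b\notin S}\bar w_b(a)\quad(a\in S),$$
and define
$$U(S)=\sum_{a\in S}\mu_a+\sum_{b\notin S}\bar\mu_b+n\sum_{v\in V}\rho_v.$$
This can be evaluated in time $O(n^2)$.

**The bound $U(S)\le2nf(S)$.** By items 2 and 3 of Lemma 6,
$$\sum_{a\in S}\mu_a+n\sum_{b\notin S}\rho_b\le n\mu_S+n\sum_{b\notin S}w_S(b)=nf(S).$$
The same argument for $\bar f$ and $V\setminus S$ bounds the remaining terms by $nf(S)$.

**The bound $f(S)\le U(S)$.** We build $S$ from $n$ sets by unions and intersections, using each set once. Bounding such expressions by (1) is also used in [3, 6]. Define
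$$P_a=T_a(\rho_a)\quad(a\in S),\qquad P_b=V\setminus\bar T_b(\rho_b)\quad(b\notin S).$$
Item 4 gives $f(P_a)\le\mu_a+n\rho_a$ and $f(P_b)\le\bar\mu_b+n\rho_b$. Thus $\sum_vf(P_v)\le U(S)$. Item 1 gives two further properties:

- $P_a$ contains $a$ and excludes every $b\notin S$ with $\rho_b\le\rho_a$, because $w_a(b)\le\rho_b\le\rho_a$.
- $P_b$ excludes $b$ and contains every $a\in S$ with $\rho_a\le\rho_b$, because $\bar w_b(a)\le\rho_a\le\rho_b$.

Order $V$ as $v_1,\dots,v_n$ by nondecreasing $\rho$. Set $Z_1=P_{v_1}$ and, for $i\ge2$,
$$Z_i=\begin{cases}Z_{i-1}\cup P_{v_i},&v_i\in S,\\ Z_{i-1}\cap P_{v_i},&v_i\notin S.\end{cases}$$
By the two properties and induction, $Z_i$ agrees with $S$ on $\{v_1,\dots,v_i\}$. Hence $Z_n=S$, and (1) gives $f(S)\le\sum_vf(P_v)\le U(S)$.

**Construction time.** The slopes of $\psi_a$ lie in $\{0,\dots,n-1\}$, so the usual recursion finds its breakpoints. Start with the supporting lines given by $T_a(0)$ and $\{a\}$. Given two supporting lines of different slopes, compute $T_a(\theta)$ where they cross. If both lines attain $\psi_a$ there, no piece lies between them. Otherwise we obtain a supporting line of strictly intermediate slope and recurse on both sides.

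This takes $O(n)$ computations of a smallest minimizer. The sets $T_a(\theta)$ at zero and at the breakpoints determine all $w_a(b)$. Doing this for each $a$, for both $f$ and $\bar f$, proves Theorem 2. ∎

## 4. Lower bounds

We use the standard indistinguishability argument [1, 2].

**Lemma 7.** Let $f_0$ be a fixed function and $f_*$ a random function, both in the input class. Suppose that $\Pr[f_*(S)\ne f_0(S)]\le\delta$ for each fixed $S$, and that every outcome has a set $S_*$ with $f_0(S_*)>\alpha f_*(S_*)$. If $q\delta<1/3$, no $q$-query algorithm finds an $\alpha$-sketch with probability at least $2/3$ on every input.

*Proof.* Run the algorithm on both functions with the same coins. Its queries on $f_0$ are independent of $f_*$, so the runs differ with probability at most $q\delta$. With positive probability, both runs therefore succeed and return the same $U$. Then $f_0(S_*)\le U(S_*)\le\alpha f_*(S_*)$, a contradiction. ∎

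### A hidden set

Let $A^*$ be a uniformly random $s$-subset of an $N$-element set $A$. For $X\subseteq A$, write
$$u=|X\setminus A^*|,\qquad p=|X\cap A^*|.$$
For fixed $X$ and integers $h\ge r\ge1$,
$$\Pr[p\ge r\text{ and }u\le h-r]\le\binom hr(s/N)^r.\tag{6}$$
Indeed, fix a subset of $X$ of size $\min(|X|,h)$. On this event it contains at least $r$ elements of $A^*$, and a union bound gives (6).

For a positive integer $j$, take $s=\lfloor\sqrt{jN}/e\rfloor$ and suppose $j\le s$. Consider the monotone submodular functions used in [1, 2]:
$$g(X)=\min(|X|,s),\qquad G(X)=\min\bigl(u+\min(p,j),\,s\bigr).$$
They differ only if $p>j$ and $u<s-j$. By (6),
$$\Pr[G(X)\ne g(X)]\le\left(\frac{es^2}{jN}\right)^j\le e^{-j}.\tag{7}$$

**Proof of Theorem 1(b).** For the upper bound, apply part (a) with $k=(\ln q)/5$. For large $n$, this uses $O(q^{1/5}n^3\log n)\le q$ queries.

The lower bound is the argument of [1] with general parameters. Take $N=n$ and $j=\lceil\ln(4q)\rceil$. If $s<j$, then $\sqrt{n/j}=O(1)$ and there is nothing to prove. Otherwise $g(A^*)/G(A^*)=s/j=\Omega(\sqrt{n/\log q})$, and Lemma 7 applies by (7). ∎

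### The linear lower bound

The product of two copies of $G$, one evaluated on a complement, is submodular. It gives a gap of $s^2/j^2=\Theta(n/\log n)$. To remove the logarithm, we modify the product so that its value on the hidden set drops from $j^2$ to $O(dj)$.

Set
$$N=\left\lfloor\frac{n-1}2\right\rfloor,\quad t=3d+3,\quad j=\lceil t\ln N\rceil,\quad D=j^2,\quad s=\left\lfloor\frac{\sqrt{jN}}e\right\rfloor.$$
For sufficiently large $n$,
$$2\le t\le j,\qquad 3D\le s\le N/2,\qquad 2Ds/N\le N^{-1/3},\qquad s^2\ge jN/8.$$

Write $x^+=\max(x,0)$, $p_t=\min(p,t)$ and $p_j=\min(p,j)$. On the nonnegative integers define
$$c(z)=\sum_{i=0}^{z-1}(2-i/D)^+.$$
This function is nondecreasing and concave, and $c(z)\le2z$. In addition to $G$, define the following functions of $X\subseteq A$:
$$H=\min(u+p_t,\,s-j),\qquad \Delta=(1-u/D)^+(p_j-p_t),$$
$$M=G-\Delta,\qquad C=c(G).$$

**Lemma 8.**

1. $G$, $H$, $C$ and $M+C$ are submodular.
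2. $0\le M-H\le G/j$.
3. When any one element is added to $X$, the increments satisfy $0\le\partial H\le\partial M$ and $\partial\Delta\ge-\frac12\partial M$. Also $\partial G,\partial C\ge0$.

*Proof.* Let $\partial_u,\partial_p$ denote forward differences in $u$ and $p$. A function of these counts is submodular if its differences $\partial_u^2$, $\partial_p^2$ and $\partial_u\partial_p$ are nonpositive.

Since $D+j\le s-j$, for $u\le D$ we have
$$G=u+p_j,\qquad H=u+p_t,\qquad M=u+\left(1-\frac uD\right)p_t+\frac uD\,p_j.\tag{8}$$
For $u\ge D$ we have $\Delta=0$ and $M=G$.

*Item 1.* Each of $G,H,C$ is a nondecreasing concave function of a monotone submodular function. Each is therefore monotone and submodular.

In both ranges of $u$, the function $M$ is concave in $p$. For $u<D$,
$$\partial_uM=1+(p_j-p_t)/D\ge1,$$
while for $u\ge D$ the increment $\partial_uM=\partial_uG$ is at most $1$ and is nonincreasing in both counts. Thus $M$ is concave in $u$.

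The mixed difference $\partial_u\partial_pM$ is positive only when $u<D$ and $t\le p<j$, where it equals $1/D$. In that case $z=u+p\le2D-2$, and
$$\partial_u\partial_pC=c(z+2)-2c(z+1)+c(z)=-1/D.$$
Hence $M+C$ is submodular.

*Item 2.* For $u\le D$, (8) gives
$$0\le M-H=(u/D)(p_j-p_t)\le u/j\le G/j.$$
For $u\ge D$, we have $0\le M-H=G-H\le j$ and $G\ge D=j^2$.

*Item 3.* The monotonicity of $G,H,C$ was noted above. There are three cases.

- If $u<D$ and $u$ increases, then $\partial H=1\le\partial M$ and $\partial\Delta\ge-j/D\ge-\frac12\ge-\frac12\partial M$.
- If $u<D$ and $p$ increases, then $\partial\Delta\ge0$. Also $\partial M\ge\partial H$ by (8), since $p_j-p_t$ is nondecreasing in $p$.
- If $u\ge D$, then $\partial\Delta=0$ and $\partial M=\partial G\ge0$. If $\partial H=1$, then $u+p_t<s-j$, so $u+p_j<s$. The added element increases $u+p_t$ and hence also $u+p_j$. Thus $\partial G=1$. ∎

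Split $V$ into two $N$-element sets $A,B$ and one or two dummy elements. Choose independent uniformly random $s$-subsets $A^*\subseteq A$ and $B^*\subseteq B$. For $S\subseteq V$, put
$$X=S\cap A,\qquad Y=B\setminus S.$$
Unprimed functions are evaluated at $X$. Primed functions are their analogues for $B^*$, evaluated at $Y$. Define
$$f_0(S)=gg'+\frac{c(g)\,g'+g\,c(g')}{j},$$
$$f_*(S)=MM'+\Delta H'+H\Delta'+\frac{CG'+GC'}{j}.$$
The function $f_0$ does not depend on the hidden sets.

**Lemma 9.** Both $f_0$ and $f_*$ are nonnegative and submodular.

*Proof.* All factors are nonnegative, including $M\ge H\ge0$.

Adding an element of $B$ to $S$ removes it from $Y$. It therefore suffices to check that each function is submodular in $X$ and in $Y$ separately, and that its mixed difference for adding one element to $X$ and one to $Y$ is nonnegative. A product of nonnegative monotone submodular functions of $X$ and of $Y$ has these properties. This handles $f_0$.

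For $f_*$, fix $Y$ and put $\kappa=M'-H'$. Since $M+\Delta=G$,
$$f_*=\left(H'+\frac{C'}j\right)G+\Delta'H+\kappa(M+C)+\left(\frac{G'}j-\kappa\right)C.$$
All four coefficients are nonnegative by item 2 of Lemma 8. Item 1 then gives submodularity in $X$. The argument for $Y$ is symmetric.

By item 3, the term $(CG'+GC')/j$ has nonnegative mixed difference. The mixed difference of the remaining terms is
$$\partial M\,\partial M'+\partial\Delta\,\partial H'+\partial H\,\partial\Delta'
\ge\left(1-\tfrac12-\tfrac12\right)\partial M\,\partial M'=0.\qquad∎$$

**Proof of Theorem 3(a).** Fix $S$. If $G=g$, $G'=g'$ and $\Delta=\Delta'=0$, then $f_*(S)=f_0(S)$.

By (7), $\Pr[G\ne g]\le N^{-t}$. The event $\Delta\ne0$ requires $p>t$ and $u<D$. Applying (6) with $r=t$ and $h=2D$ gives
$$\Pr[\Delta\ne0]\le(2Ds/N)^t\le N^{-t/3}=N^{-d-1}.$$
The same bounds hold for the primed functions, so
$$\Pr[f_*(S)\ne f_0(S)]\le4N^{-d-1}=o(n^{-d}).\tag{9}$$

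Now take $S_*=A^*\cup(B\setminus B^*)$. Then $f_0(S_*)\ge s^2$. On both sides $u=0$ and $p=s$, so
$$G=j,\qquad H=M=t,\qquad\Delta=j-t,\qquad C\le2j.$$
Therefore $f_*(S_*)\le t^2+2t(j-t)+4j\le(2t+4)j$, and for large $n$,
$$\frac{s^2}{f_*(S_*)}\ge\frac{N}{16(t+2)}\ge\frac N{128d}>\frac n{300d}.\tag{10}$$
Lemma 7 completes the proof. ∎

**Proof of Theorem 3(b).** Give weight $1$ to each element of $A$ and weight $N+1$ to each element of $B$. Give one dummy $z$ weight $N^2-2Ns\ge0$, and any other dummy weight zero. Half the total weight is
$$s+(N+1)(N-s).$$
In particular, $S_*$ is feasible.

If a feasible $S$ excludes $z$, reducing its weight modulo $N+1$ shows that $|X|=s$, and hence $|Y|=s$. If it contains $z$, the same argument applied to its complement gives $|X|=|Y|=N-s\ge s$. Thus $f_0(S)\ge s^2$ for every feasible $S$.

Make the algorithm query its output as one extra query. By (9) and the coupling in Lemma 7, its output on $f_*$ satisfies $f_*(S)=f_0(S)$ with probability $1-o(1)$. By (10), that output is either infeasible or worse than $S_*$ by a factor exceeding $n/(300d)$. Some choice of the hidden sets therefore defeats the algorithm. ∎

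For polynomially many queries, this bound is tight up to a constant. Exhaustively minimizing the sketch of Theorem 2 over the feasible sets gives a $2n$-approximation with no further queries.

## 5. Optimization: proof of Theorem 4

Assume $n\ge3$ and put $k=\ln n$.

**(a)** Compute the list from Theorem 1(a). Approximately minimize each listed function over the feasible family, and return the candidate of smallest $f$-value.

Some listed $\ell$ has value at most $6\sqrt{n/k}\,\mathrm{OPT}$ on an optimal set. The constant term of $\ell$ is nonnegative, so a $\gamma$-approximation for its linear part returns a set $S$ with
$$f(S)\le\ell(S)\le6\gamma\sqrt{n/k}\,\mathrm{OPT}.$$

**(b)** The function $f^\uparrow(S)=\min_{T\supseteq S}f(T)$ is nonnegative and monotone, and can be evaluated in polynomial time. It is submodular, as one sees by taking the union and intersection of minimizing supersets. The feasible family is closed upward, so $f$ and $f^\uparrow$ have the same optimum.

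For linear costs the problem is minimum knapsack, which has a fully polynomial approximation scheme [11]. Apply (a) to $f^\uparrow$, and replace its output $S$ by a superset attaining $f^\uparrow(S)$.

**(c)** We repeatedly assign half of the remaining elements. The costs decrease geometrically because the ground set shrinks, an effect also used in [6].

Put
$$\lambda=\max\Bigl\{\max_hf_h(\emptyset),\ \max_i\min_hf_h(i)\Bigr\}.$$
Then $\lambda\le\mathrm{OPT}\le n\lambda$. We try each $\beta=2^r\lambda$ with $0\le r\le\lceil\log_2n\rceil$ and return the best complete assignment. Consider a value with $\mathrm{OPT}\le\beta\le2\,\mathrm{OPT}$.

Let $E$ be the set of unassigned elements. While $|E|\ge k$, perform the following round.

1. Use Theorem 1(a) to compute a $6\sqrt{|E|/k}$-sketch $U_h$ of each $f_h$ restricted to $E$.
2. For $h=1,\dots,m$, give machine $h$ a largest set $T_h$ of still unassigned elements satisfying $U_h(T_h)\le6\beta\sqrt{|E|/k}$.

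Step 2 is performed by sorting the coefficients of each listed affine function. Concatenating $O(\log(mn))$ independent lists for each sketch makes all sketches valid with high probability.

Let $O_1,\dots,O_m$ be an optimal partition, and let $E'$ be the set still unassigned after the round. The set $O_h\cap E'$ was a candidate for machine $h$. Hence
$$|E|-|E'|=\sum_h|T_h|\ge\sum_h|O_h\cap E'|=|E'|.$$
So each round at least halves $|E|$. We abandon any guess $\beta$ for which a round fails to do so.

When fewer than $k$ elements remain, assign each to a machine minimizing its singleton cost. By (1), every machine has final load at most
$$6\beta\sqrt{n/k}\sum_{r\ge0}2^{-r/2}+k\lambda=O\bigl(\sqrt{n/\log n}\bigr)\cdot\mathrm{OPT}.\qquad∎$$

The lower bounds of [1] for cardinality-constrained minimization and uniform load balancing show that all three parts of Theorem 4 are tight up to constant factors.

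## 6. Open questions

We do not know whether factor $O(\sqrt{n/\log n})$ for monotone functions is attainable in deterministic polynomial time. We also leave open the optimal factor for symmetric functions. For these, an $O(n)$-sketch can be computed [3], and a succinct $\sqrt n$-sketch is known to exist [5].
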